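\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ave}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\ee}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\Sz}{\mathrm{Sz}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[$L_p$ regularity and Szemer\'edi's theorem]{$L_p$ regularity and Szemer\'edi's theorem at the random threshold}
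\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \textit{Mathematics Subject Classification}: 11B30, 11B25, 11N36, 05D40.}
\thanks{\textit{Key words}: relative Szemer\'edi theorem, $L_p$ regularity, inverse theorem, narrow progressions.}

\begin{abstract}
We show that $L_p$ regularity, tested on a fixed small family of sets, implies the relative Szemer\'edi theorem with no linear forms condition. The main tool is an inverse theorem: for every $k$ and every small $\eta$, the count of $k$-term progressions modulo a prime $N$ is controlled, to accuracy $\eta$, by $N^{\eta^{-600}}$ functions. We deduce Szemer\'edi's theorem down to density $N^{-1/(k-1)+\ee}$ for dependent random sets which satisfy weak upper-tail estimates. As an application, we determine the optimal exponent for narrow progressions in dense subsets of sifted sets of small dimension.
\end{abstract}

\maketitle

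\tableofcontents


\section{Introduction}

\noindent 1.1. A relative Szemer\'edi theorem asserts that every dense subset of a sparse, well distributed set contains long arithmetic progressions. We prove such a theorem assuming only upper bounds for the mass which the sparse set gives to a small collection of test sets. Nothing is assumed about the number of copies of any configuration. This makes it possible to reach the threshold of truly random sets in some deterministic problems.
\medskip

\noindent 1.2. There are two established ways of transferring Szemer\'edi's theorem to sparse sets. The first is due to Green and Tao \cite{GT1}, and was simplified in \cite{CFZ} and extended to $L_p$ majorants in \cite{DKK}. It assumes a linear forms condition and applies the Cauchy--Schwarz inequality about $k$ times. For $k$-term progressions in $\zz/N\zz$ it therefore reaches density $N^{-c_k}$, where $c_k$ is exponentially small in $k$.

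The second is due to Conlon and Gowers \cite{CG} and Schacht \cite{Sch}; see also \cite{BMS,ST}. It reaches the optimal density $N^{-1/(k-1)}$. However, it takes a union bound over roughly $\exp(N^{1-1/(k-1)})$ events, and so it needs a great deal of independence.
\medskip

\noindent 1.3. The gap between these methods is most visible in the problem of narrow progressions. Tao and Ziegler \cite{TZ} proved that every dense set of primes up to $X$ contains a $k$-term progression with common difference $(\log X)^{O_k(1)}$. Shao \cite{Sh1,Sh2} obtained the exponent $(k-1)2^{k-2}$ and, recently, $k2^{k-3}+\ee$. The exponent predicted by the random model is $k-1$.

The same question can be asked for a sifted set of density $(\log X)^{-\kappa}$, where the prediction is $\kappa(k-1)$. Such a set is polynomially sparse in an interval of polylogarithmic length. In view of Behrend's example \cite{Be}, no bound in the dense Szemer\'edi theorem, including the quasipolynomial bound of \cite{OA}, answers the question by itself.
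\medskip

\noindent 1.4. We now fix the setting. Throughout, $k\ge3$ is an integer, $N>k$ is a prime, $G=\zz/N\zz$, and $\mu$ is the uniform probability measure on $G$. We write
\[ \Lambda(f_1,\dots,f_k)=\ave_{x,d\in G}\prod_{i=1}^k f_i(x+id) \ \text{ and } \ \Lambda(f)=\Lambda(f,\dots,f). \]
By a \emph{progression} we mean a $k$-term arithmetic progression with nonzero difference.

The notion of $L_p$ regularity comes from \cite{BCCZ}. In \cite[Proposition 4.1]{DKK} it is related to a H\"older-type inequality on a family of test sets, and we take an inequality of this kind as the definition.

\begin{defn} \label{d1.1}
Let $C\ge 1$ and $1<p\le\infty$, and let $\cals$ be a family of subsets of $G$. A function $f\colon G\to[0,\infty)$ is \emph{$(C,p)$-regular on $\cals$} if $\int_B f\,d\mu\le C\mu(B)^{1-1/p}$ for every $B\in\cals$.
\end{defn}

The following probabilistic variant does not refer to any particular family.

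\begin{defn} \label{d1.2}
Let $C\ge1$, $\kappa\ge0$ and $m_*\ge1$. A random function $\nu\colon G\to[0,\infty)$ is \emph{$(C,\kappa)$-regular up to level $m_*$} if for every $B\subseteq G$ and every integer $1\le m\le m_*$,
\begin{equation} \label{e1.1}
\prob\Big(\int_B\nu\,d\mu> Cm^{\kappa}\mu(B)+\frac1{\log N}\Big)\le N^{-m}.
\end{equation}
\end{defn}

The estimate \eqref{e1.1} is one-sided, and it may deteriorate polynomially as the required confidence grows. This is the kind of information which an upper bound sieve provides.


\section{Statement of the main results}

\noindent 2.1. \textbf{Inverse theorem.} Our first result shows that there are very few obstructions to counting progressions.

\begin{thm} \label{t2.1}
For every $k\ge3$ there exists $\eta_0>0$ with the following property. For every $0<\eta\le\eta_0$ and every prime $N>k$ there is a family $\calf_\eta$ of at most $N^{\eta^{-600}}$ functions from $G$ to $[-1,1]$ such that
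\begin{equation} \label{e2.1}
|\Lambda(f_1,\dots,f_k)|\le \max_{\phi\in\calf_\eta}|\langle f_a,\phi\rangle|+\eta
\end{equation}
for all $f_1,\dots,f_k\colon G\to[-1,1]$ and every $1\le a\le k$.
\end{thm}

The number $600$ has not been optimized. What matters is that it does not depend on $k$, and that $\eta$ may be a negative power of $N$. Linear phases show that the size of $\calf_\eta$ must be at least a power of $N$.

For fixed $\eta$, a family of size $N^{O_{k,\eta}(1)}$ can be obtained from the inverse theorem for the Gowers norms \cite{GTZ} by counting nilsequences; compare \cite{Al}. However, the quasipolynomial bounds of \cite{LSS} give no information when $\eta$ is a power of $N$. Bounds for the complexity of related classes of functions play a central role in \cite{BG,CG}.

The proof, given in Section 4, uses neither Gowers norms nor nilsequences. The extremal functions solve a nonlinear fixed point equation, and we follow the solution from small scales to large scales by a version of Newton's method.
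\medskip

\noindent 2.2. \textbf{Relative Szemer\'edi theorems.} As noted in \cite{DKK}, in the setting of hypergraphs $L_p$ regularity has to be supplemented by a linear forms condition. For progressions, a suitable choice of test sets makes this condition unnecessary.

\begin{thm} \label{t2.2}
Let $k\ge3$, $C\ge1$, $1<p\le\infty$ and $0<\delta\le1$. There exist $c,K>0$ such that for every sufficiently large prime $N$ there is a family $\cals$ of subsets of $G$ with the following properties.
\begin{enumerate}
\item[(a)] For every $0<\beta\le1$, at most $N^{K\beta^{-2010k}}$ members of $\cals$ have measure at least $\beta$.
\item[(b)] If $f$ is $(C,p)$-regular on $\cals$ and $\int f\,d\mu\ge\delta$, then $\Lambda(f)\ge c$.
\end{enumerate}
\end{thm}

Because $\cals$ is so small, regularity on $\cals$ can be verified by a union bound without knowing what the test sets are. This leads to the next theorem.

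\begin{thm} \label{t2.3}
For every $k\ge3$, $C\ge1$ and $0<\delta\le1$ there exists $\kappa=\kappa(k,C,\delta)>0$ with the following property. Let $\ee,\gamma>0$, let $N$ be a prime which is sufficiently large in terms of $k,C,\delta,\ee,\gamma$, and let $\nu$ be a random function which is $(C,\kappa)$-regular up to level $N^{1-1/(k-1)+\ee}$. Then, with probability at least $1-\gamma$, every $A\subseteq G$ with $\int_A\nu\,d\mu\ge\delta$ contains a progression.
\end{thm}

By Chernoff's inequality, the normalized indicator of a binomial random set of density $\alpha$ is $(6,0)$-regular up to level $\alpha N/(2\log^2N)$. Thus the level in Theorem \ref{t2.3} corresponds to density $N^{-1/(k-1)+\ee+o(1)}$, and the exponent $1-1/(k-1)$ cannot be lowered.

The case $\kappa=0$ is within reach of the container method \cite{BMS,ST}. When $\kappa>0$, a union bound over containers loses a power of $N$ in density, and by Behrend's example the dense Szemer\'edi theorem cannot absorb such a loss.
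\medskip

\noindent 2.3. \textbf{Consequences.} Given a set $\calq$ of primes, let $S_\calq(X)$ be the set of positive integers up to $X$ with no prime factor in $\calq$. We say that $\calq$ has \emph{dimension} $\kappa$ if it has natural density $\kappa$ within the primes. In small dimension we confirm the prediction of the random model for progressions of every length.

\begin{thm} \label{t2.4}
For every $k\ge3$ and $0<\delta\le1$ there exists $\kappa_0>0$ with the following property. Let $\calq$ have dimension $0<\kappa\le\kappa_0$, let $\ee>0$, and let $X$ be sufficiently large.
\begin{enumerate}
\item[(a)] Every $A\subseteq S_\calq(X)$ with $|A|\ge\delta|S_\calq(X)|$ contains a progression with common difference at most $(\log X)^{\kappa(k-1)+\ee}$.
\item[(b)] Some subset of $S_\calq(X)$ of relative density $1-o(1)$ contains no progression with common difference at most $(\log X)^{\kappa(k-1)-\ee}$.
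\end{enumerate}
\end{thm}

For example, if $\ell$ is a prime which is large in terms of $k$ and $\delta<1$, then the exact exponent for the integers with no prime factor congruent to $1$ modulo $\ell$ is $(k-1)/(\ell-1)$.

Theorem \ref{t2.4} falls short of the original question in two respects. It does not cover the primes, for which $\kappa=1$, and our value of $\kappa_0$ depends on $\delta$ as well as on $k$.


\section{Background material}

We write $[n]=\{1,\dots,n\}$. Averages, inner products and $L_2$ norms on a finite set refer to its uniform probability measure. A kernel $\alpha\colon U\times Q\to\rr$ is identified with the operator $L_2(Q)\to L_2(U)$ given by $(\alpha h)(u)=\ave_{z\in Q}\,\alpha(u,z)h(z)$.
\medskip

\noindent 3.1. \textbf{Szemer\'edi's theorem.} We use the following standard form of the theorem of \cite{Sz}; see \cite[Proposition 2.3]{GT1}. For every $\delta>0$ there exists $\Sz(k,\delta)>0$ such that, for large $N$, every $h\colon G\to[0,1]$ with $\int h\,d\mu\ge\delta$ satisfies $\Lambda(h)\ge\Sz(k,\delta)$.
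\medskip

\noindent 3.2. \textbf{Probabilistic inequalities.} Besides Chernoff's inequality, we need two results which can be found in \cite[Chapter 2]{JLR}.

Let $R$ be a random set whose elements are selected independently, and let $(P_i)$ be a finite list of sets. Put $\Delta_0=\sum_i\prob(P_i\subseteq R)$ and $\Delta=\sum\prob(P_i\cup P_j\subseteq R)$, where the second sum is over all ordered pairs with $P_i\cap P_j\ne\emptyset$, including $i=j$. \emph{Janson's inequality} states that $R$ contains no $P_i$ with probability at most $\exp(-\Delta_0^2/2\Delta)$.

Next, let $Y$ be a function of independent variables which changes by at most $c_i$ when the $i$-th variable is changed. The \emph{bounded differences inequality} states that $\prob(Y\ge\ave Y+t)\le\exp(-t^2/2\sum c_i^2)$.
\medskip

\noindent 3.3. \textbf{Two approximation lemmas.} The first expresses the compactness of integral operators.

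\begin{lem} \label{l3.1}
Let $\alpha\colon U\times Q\to[-M,M]$ be a kernel and $\ee>0$. Then the set $\{\alpha h:|h|\le1\}$ has an $\ee$-net in $L_2(U)$ with at most $(1+4M/\ee)^{4M^2/\ee^2}$ elements.
\end{lem}

\begin{proof}
At most $4M^2/\ee^2$ singular values of $\alpha$ exceed $\ee/2$. Hence the set lies within $\ee/2$ of a ball of radius $M$ in a space of at most this dimension. Take an $\ee/2$-net of that ball.
\end{proof}

The second is a weak regularity lemma in the style of \cite{FK,TTV}.

\begin{lem} \label{l3.2}
Let $\eta,\vartheta>0$ and let $\calt$ be a finite family of functions $G\to[-1,1]$. There is a family $\calg$ of at most $(2|\calt|+3)^{\eta^{-2}}$ functions $G\to[0,1]$ such that for every $h\colon G\to[0,1]$ some $g\in\calg$ satisfies $|\langle h-g,\phi\rangle|\le\eta$ for all $\phi\in\calt\cup\{\one_{[g>\vartheta]}\}$.
\end{lem}

\begin{proof}
Start with $g=0$. If the conclusion fails for some $\phi$, add $\pm\eta\phi$ to $g$, with the sign of $\langle h-g,\phi\rangle$, and truncate the result to $[0,1]$. This decreases $\|h-g\|_{L_2}^2$ by at least $\eta^2$. So there are at most $\eta^{-2}$ steps, and at each of them we either stop or make one of $2|\calt|+2$ choices.
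\end{proof}


\section{An inverse theorem for progressions}

In this section we prove Theorem \ref{t2.1}. Implied constants depend only on $k$, and $\eta$ is small in terms of $k$. We set
\begin{equation} \label{e4.1}
\tau=\eta^2,\quad \lambda=\eta^3,\quad \rho=\lambda^5,\quad r=\lambda^{10},\quad \ee=\lambda^{13},\quad t_0=\lambda^{-65}.
\end{equation}

\noindent 4.1. \textbf{A fixed point equation.} Fix $a\in[k]$ and $\xi=f_a\colon G\to[-1,1]$, and let $\cali=[k]\setminus\{a\}$. Choose functions $f_i\colon G\to[-1,1]$, for $i\in\cali$, which maximize
\[ \Lambda(f_1,\dots,f_k)-\frac\tau2\sum_{i\in\cali}\|f_i\|_{L_2}^2. \]
Then $\Lambda(f_1,\dots,f_k)$ is within $k\tau$ of the largest possible value of the left-hand side of \eqref{e2.1} for this $\xi$. Optimizing a single value $f_i(x)$, we find that
\begin{equation} \label{e4.2}
f_i=\max\{-1,\min\{1,D_i/\tau\}\}, \ \text{ where } \ D_i(x)=\ave_{d\in G}\prod_{m\ne i}f_m\big(x+(m-i)d\big).
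\end{equation}

\begin{prop} \label{p4.1}
There is a list of at most $N^{\lambda^{-199}}$ tuples $(\hat f_i)_{i\in\cali}$ of functions $G\to[-1,1]$, not depending on $\xi$, one of which satisfies $\|\hat f_i-f_i\|_{L_2}=O(r)$ for every $i\in\cali$.
\end{prop}

Theorem \ref{t2.1} follows by letting $\calf_\eta$ consist of the functions $x\mapsto\ave_d\prod_{i\in\cali}\hat f_i(x+(i-a)d)$, for all $a$ and all tuples in the corresponding list. If $N<t_0$, then Proposition \ref{p4.1} is proved by rounding all values of the functions $f_i$. So we assume that $N\ge t_0$.

The idea of the proof is as follows. If the functions $f_i$ are known to accuracy $r$ on a window, then \eqref{e4.2} predicts them on a larger window. The part of the prediction error which is quadratic in the old errors is negligible. The linear part is amplified by $1/\tau$, but it is essentially finite dimensional, and so a bounded amount of information corrects it. The linearized operators involve the unknown function $\xi$, and for this reason we carry their leading singular vectors along as well.
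\medskip

\noindent 4.2. \textbf{The linearized operators.} For distinct $i,j\in\cali$ define a kernel on $G\times G$ by
\[ K_{ij}(x,y)=\prod_{m\in[k]\setminus\{i,j\}}f_m\Big(x+\frac{m-i}{j-i}(y-x)\Big). \]
Note that $K_{ji}$ is the transpose of $K_{ij}$. Since $|K_{ij}|\le1$, fewer than $\lambda^{-2}$ of its singular values exceed $\lambda$. Hence there is $\theta\in[\lambda,2\lambda]$ such that no singular value lies in $(\theta,(1+\lambda^2/4)\theta]$. Separating the singular values which exceed $\theta$, we write
\begin{equation} \label{e4.3}
K_{ij}(x,y)=\sum_{s=1}^{n}\sigma_s\, v_s^{ij}(x)\,v_s^{ji}(y)+T(x,y).
\end{equation}
The objects $\theta,n,\sigma_s,T$ depend on the pair, and for $K_{ji}$ we use the transposed decomposition. When $i,j$ are understood we write $v_s=v_s^{ij}$ and $w_s=v_s^{ji}$. The systems $(v_s)$ and $(w_s)$ are orthonormal, $Tw_s=0$, $T^*v_s=0$, and
\begin{equation} \label{e4.4}
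n\le\lambda^{-2},\qquad (1+\lambda^2/4)\,\theta\le\sigma_s\le1,\qquad \|T\|_{\mathrm{op}}\le\theta.
\end{equation}
From $\sigma_sv_s=K_{ij}w_s$ and its transpose we also get $|v_s|,|w_s|\le\lambda^{-1}$ and $|T|\le2\lambda^{-3}$.
\medskip

\noindent 4.3. \textbf{Windows and cells.} For $t\ge t_0$ and $m\in[k]$ set
\[ Q_m(t)=\{u\in\zz^3:\|u\|_\infty\le(k^2+m^2)t\} \ \text{ and } \ t^+=\Big(1+\frac1{4k^2}\Big)t. \]
A \emph{scale} is a term of the sequence $t_0,t_0^+,t_0^{++},\dots$ which is at most $N$.

Let $t$ be a scale, let $\ell=\lfloor t/(20k\cdot k!)\rfloor$, and let $i\in\cali$. We partition $Q_i(t^+)$ into $O(1)$ \emph{cells}. Each cell is a product of three arithmetic progressions with difference $k!$, each having between $\ell$ and $2\ell$ terms. For every cell $I$ we fix $u_I\in I$ and a point $d_I\in\zz^3$ nearest to $2iu_I/(k^2+i^2)$.

The next fact lets us extrapolate even the middle terms of a progression. It relies on the strict convexity of $m\mapsto k^2+m^2$.

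\begin{fact} \label{f4.2}
If $u\in I$, $d\in\zz^3$, $\|d-d_I\|_\infty\le2k!\,\ell$ and $m\ne i$, then $u+(m-i)d\in Q_m(t)$.
\end{fact}

\begin{proof}
We have
\[ 0\le 1+\frac{2i(m-i)}{k^2+i^2}=\frac{k^2+m^2-(m-i)^2}{k^2+i^2}\le\frac{k^2+m^2-1}{k^2+i^2}. \]
Multiplying $u_I$ by this number gives a vector of norm at most $(k^2+m^2-1)t^+\le(k^2+m^2-\frac12)t$. This vector differs from $u+(m-i)d$ by at most $5k\cdot k!\,\ell\le t/4$.
\end{proof}

We use Fact \ref{f4.2} in two ways.
\begin{enumerate}
\item[(W1)] Let $E=\{0,\dots,\ell-1\}^3$ and $\mathbf d=d_I+\mathbf b-\mathbf b'$, where $\mathbf b,\mathbf b'$ are independent and uniform in $E$. For fixed $u\in I$ and $m\ne i$, the point $u_m=u+(m-i)\mathbf d$ lies in $Q_m(t)$ and takes each value with probability $O(1/|Q_m(t)|)$.
\item[(W2)] Let $j\in\cali\setminus\{i\}$ and $J=I+(j-i)d_I\subseteq Q_j(t)$. For $u\in I$ and $y\in J$ the vector $d=(y-u)/(j-i)$ belongs to $\zz^3$, and $u+(m-i)d\in Q_m(t)$ for $m\ne i,j$. If one of $u,y$ is fixed and the other is uniform, then this point takes each value with probability $O(1/|Q_m(t)|)$.
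\end{enumerate}

\noindent 4.4. \textbf{Sampling.} Given an affine map $\pi\colon\zz^3\to G$, we regard functions and kernels on $G$ as functions and kernels on $\zz^3$ by composing with $\pi$. The treatment of operator norms below is the usual one for sampled integral operators; compare \cite{KG}.

\begin{lem} \label{l4.3}
There is a nonconstant affine map $\pi$ such that the following hold for every scale $t$, all distinct $i,j\in\cali$, and every cell $I$ of $Q_i(t^+)$, with $J$ as in \emph{(W2)}.
\begin{enumerate}
\item[(a)] The function $u\mapsto\ave_{\mathbf d}\prod_{m\ne i}f_m(u_m)$ is within $\ee$ of $D_i$ in $L_2(I)$.
\item[(b)] The restrictions of $T$ to $I\times J$ and to $I\times Q_j(t)$ have operator norm at most $\theta+\ee$.
\item[(c)] For the restriction to $I\times J$ we have $\|Tw_s\|_{L_2(I)}\le\ee$ and $\|T^*v_s\|_{L_2(J)}\le\ee$. Moreover, the Gram matrices of $(v_s)$ in $L_2(I)$ and of $(w_s)$ in $L_2(J)$ are entrywise within $\ee$ of the identity.
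\end{enumerate}
\end{lem}

\begin{proof}
Choose $\pi$ uniformly at random. Points which are affinely independent modulo $N$ have independent, uniformly distributed images. Since $t\le N$, a proper affine subspace modulo $N$ contains $O(t^2)$ points of any box of side $O(t)$. Therefore up to four independent random points of such a box, each taking every value with probability $O(t^{-3})$, are affinely independent with probability $1-O(1/t)$.

Let $U$ be $J$ or $Q_j(t)$, and write $T_{I,U}$ for the restriction of $T$ to $I\times U$. The squared Hilbert--Schmidt norm of $T_{I,U}^*T_{I,U}-T_{G,U}^*T_{G,U}$ is
\[ \ave_{y,y'\in U}\big|\ave_{u\in I}T(u,y)T(u,y')-\ave_{x\in G}T(x,y)T(x,y')\big|^2. \]
Expand the square as an average over $u,u',y,y'$. The affinely independent quadruples contribute zero in expectation over $\pi$, so the expectation is $O(\lambda^{-12}/t)$. The same bound holds for $T_{G,U}T_{G,U}^*-TT^*$. By Markov's inequality, $\|T_{I,U}\|_{\mathrm{op}}^2\le\theta^2+\ee^2$ except with probability $O(\lambda^{-12}\ee^{-4}/t)=O(\lambda^{-64}/t)$.

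The same expansion shows that each of the $O(\lambda^{-4})$ errors in (a) and (c) has mean square $O(\lambda^{-8}/t)$. Thus the probability that some requirement fails at scale $t$ is $O(\lambda^{-64}/t)$. The sum of these probabilities over all scales is $O(\lambda)$, and $\pi$ is constant with probability $N^{-3}$.
\end{proof}

\noindent 4.5. \textbf{The continuation step.} Fix $\pi$ as in Lemma \ref{l4.3}. An \emph{approximation at $t$} consists of functions $\tilde f_i\colon Q_i(t)\to[-1,1]$ and $\tilde v_s^{ij}\colon Q_i(t)\to[-\lambda^{-1},\lambda^{-1}]$, for all distinct $i,j\in\cali$ and all $s$, such that
\[ \|\tilde f_i-f_i\|_{L_2(Q_i(t))}\le r \ \text{ and } \ \|\tilde v_s^{ij}-v_s^{ij}\|_{L_2(Q_i(t))}\le\rho. \]

We gather information by \emph{queries}. In a query we have a kernel $\alpha$ with $|\alpha|\le\lambda^{-3}$ which is determined by the information recorded so far, and an arbitrary function $h$ with $|h|\le1$. We record an element of the net of Lemma \ref{l3.1} which is within $\ee$ of $\alpha h$. By \eqref{e4.1}, a query has at most $\exp(\lambda^{-33})$ possible answers. The function $h$ itself is never recorded.

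\begin{lem} \label{l4.4}
Given an approximation at a scale $t$, an approximation at $t^+$ can be computed from the answers to $O(\lambda^{-6})$ queries.
\end{lem}

\begin{proof}
It is enough to fix $i\in\cali$ and a cell $I$ of $Q_i(t^+)$, and to approximate in $L_2(I)$.
\smallskip

\noindent\emph{Step 1: the singular vectors.} Fix $j\in\cali\setminus\{i\}$ and let $J$ be as in (W2). In this step $K=K_{ij}$ and $T$ are restricted to $I\times J$. Suppose that we know functions $\tilde w_s$, bounded by $\lambda^{-1}$, with $\|\tilde w_s-w_s\|_{L_2(J)}\le\rho'$ for all $s$, where $\rho\le\rho'=O(\rho)$. The given approximation provides such functions, since $|Q_j(t)|=O(|J|)$.

By Lemma \ref{l4.3}(c), the matrix $(\langle w_{s'},\tilde w_s\rangle_J)$ is entrywise within $3\rho'$ of the identity, and $n\rho'=O(\lambda^3)$. Inverting it by a Neumann series, we obtain for each $s$ a combination $\hat w_s=\sum_{s'}\beta_{s'}\tilde w_{s'}$ with
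\[ \sum_{s'}|\beta_{s'}|\le1+O(\lambda^3) \ \text{ and } \ \langle w_{s'},\hat w_s\rangle_J=\one_{s'=s}. \]
By \eqref{e4.3}, we have $K\hat w_s=\sigma_sv_s+T\hat w_s$. Parts (b) and (c) of Lemma \ref{l4.3} give
\[ \|T\tilde w_{s'}\|_{L_2(I)}\le\ee+(\theta+\ee)\rho'\le\big(1+O(\lambda^3)\big)\theta\rho'. \]
The spectral gap in \eqref{e4.4} now yields
\begin{equation} \label{e4.5}
\|\sigma_s^{-1}K\hat w_s-v_s\|_{L_2(I)}\le(1-\lambda^2/5)\rho'.
\end{equation}

Let $\tilde K$ be obtained from $K$ by replacing $f_m$ with $\tilde f_m$ for every $m\in\cali\setminus\{i,j\}$, keeping the factor $\xi$. By (W2), replacing $K$ with $\tilde K$ in \eqref{e4.5} costs $O(r\lambda^{-2})=O(\lambda^8)$. Again by (W2), each function $\sigma_s^{-1}\beta_{s'}\tilde K\tilde w_{s'}$ has the form $\alpha h$, where $\alpha$ is a known kernel on $I\times Q_a(t)$ of size $O(\lambda^{-2})$ and $h=(\lambda\beta_{s'}/2\sigma_s)\,\xi$.

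We query these $n$ functions, add the answers, and truncate to $[-\lambda^{-1},\lambda^{-1}]$. The result approximates $v_s$ in $L_2(I)$ within
\[ (1-\lambda^2/5)\rho'+O(\lambda^8)+n\ee\le(1-\lambda^2/6)\rho'. \]
The same argument applies to the transposed kernel and takes us from $I$ back to $J$. After $O(\lambda^{-2})$ alternations, each using $n^2$ queries, we have functions $\tilde v_s$ within $\rho$ of $v_s$ in $L_2(I)$. We do this for every $j$.
\smallskip

\noindent\emph{Step 2: the function $f_i$.} In what follows $j$ ranges over $\cali\setminus\{i\}$. Let $e_j=f_j-\tilde f_j$, and for $u\in I$ put
\[ Z(u)=\ave_{\mathbf d}\,\xi(u_a)\prod_j\tilde f_j(u_j). \]
By (W1), we have $\ave_{\mathbf d}|e_j(u_j)|^2=O(r^2)$ for every $u\in I$. Hence, expanding $\prod_j(f_j-e_j)$ and bounding the terms with at least two errors, we get
\begin{equation} \label{e4.6}
\ave_{\mathbf d}\prod_{m\ne i}f_m(u_m)=Z(u)+\sum_j\ave_{\mathbf d}\,K_{ij}(u,u_j)e_j(u_j)+O(r^2).
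\end{equation}

Fix $j$ and insert \eqref{e4.3}. For $z\in\zz^3$ let $U_z=z-(j-i)E$ and $U_z'=U_z+(j-i)d_I$. Then $\prob(u_j=y)=\ell^{-6}\sum_z\one_{U_z}(u)\one_{U'_z}(y)$. So, with $T$ restricted to $I\times Q_j(t)$,
\[ \ave_{\mathbf d}\,T(u,u_j)e_j(u_j)=\frac{|Q_j(t)|}{\ell^6}\sum_z\one_{U_z}(u)\cdot T(\one_{U'_z}e_j)(u). \]
Only $O(t^3)$ values of $z$ contribute. By Lemma \ref{l4.3}(b), this function has norm $O(\lambda r)$ in $L_2(I)$.

The remaining part is $\sum_s\sigma_sv_sc_s$, where $c_s(u)=\ave_{\mathbf d}\,w_s(u_j)e_j(u_j)=O(r/\lambda)$. Replacing $v_s$ with the function $\tilde v_s$ from Step 1 costs $O(n\rho r/\lambda)=O(\lambda^2r)$. By \eqref{e4.6} and Lemma \ref{l4.3}(a), we conclude that
\[ \Big\|D_i-Z-\sum_j\sum_s\sigma_s\tilde v_sc_s\Big\|_{L_2(I)}=O(\lambda r), \]
where the terms of the inner sum depend on $j$.

By (W1), each of $Z$ and $\sigma_s\tilde v_sc_s$ has the form $\alpha h$ with $\alpha$ known and of size $O(\lambda^{-2})$. We take $h=\xi$ in the first case and $h=\lambda\sigma_sw_se_j/2$ in the second. Since $n\ee\le\lambda r$, it follows that $O(\lambda^{-2})$ queries determine $D_i$ within $O(\lambda r)$. By \eqref{e4.2}, they determine $f_i$ within $O(\lambda r/\tau)=O(\eta r)\le r$.
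\end{proof}

\noindent 4.6. \textbf{Proof of Proposition \ref{p4.1}.} We record the map $\pi$, for which there are at most $N^4$ choices. We also record the numbers $n$ in \eqref{e4.3} and an approximation at $t_0$, obtained by rounding all values. For these there are at most
\[ \exp\big(O(t_0^3\lambda^{-2}\log\lambda^{-1})\big)\le\exp(\lambda^{-198}) \]
choices. Then we apply Lemma \ref{l4.4} at each of the $O(\log N)$ scales. The number of possible records is at most
\[ N^4\exp\big(\lambda^{-198}+O(\lambda^{-39}\log N)\big)\le N^{\lambda^{-199}}, \]
and the set of possible records does not depend on $\xi$.

The record determines an approximation at some $t$ with $N<t\le2N$. The cube $[N]^3$ is a positive proportion of $Q_i(t)$, and $\pi$ maps it onto $G$ with fibers of equal size. We let $\hat f_i(x)$ be the average of $\tilde f_i$ over the fiber of $x$. Then $\|\hat f_i-f_i\|_{L_2(G)}=O(r)$, which proves Proposition \ref{p4.1} and Theorem \ref{t2.1}. \qed


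\section{Dense models for $L_p$ regular functions}

\noindent 5.1. \textbf{Reducing the height.} By Theorem \ref{t2.1}, a function bounded by $M$ has a model in a family of size $N^{M^{O(k)}}$. If we test the function on the level sets of these models, then we can truncate its model at height $\sqrt M$ and repeat.

\begin{prop} \label{p5.1}
Let $\zeta\ge1$ and let $L$ be an integer which is sufficiently large in terms of $k$. Set $M_{-1}=\zeta$, and for $j\ge0$ set $M_j=L^{2^j}$ and $m_j=M_j^{1005k}$. For every prime $N>k$ there are families $\cals_0,\cals_1,\dots$ of subsets of $G$ with the following properties.
\begin{enumerate}
\item[(a)] We have $|\cals_j|\le N^{m_j}$, and $\mu(B)\le2/M_{j-1}$ for every $B\in\cals_j$.
\item[(b)] Let $J\ge0$ and $f\colon G\to[0,M_J]$ with $\int f\,d\mu\le1$, and put $\omega_j(f)=\max_{B\in\cals_j}\int_Bf\,d\mu$. Then there exists $h\colon G\to[0,\zeta]$ such that
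\[ \int h\,d\mu\ge\int f\,d\mu-\sum_{j=0}^J\omega_j(f)-\frac1L \ \text{ and } \ \Lambda(h)\le\Lambda(f)+\frac1L. \]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta_j=M_j^{-k-2}$. We define the families recursively. Let $\calt_j$ consist of the constant function $1$, the family $\calf_{\eta_j}$, and the indicators of all sets in $\cals_0,\dots,\cals_{j-1}$. Apply Lemma \ref{l3.2} to $\calt_j$ with $\eta=\eta_j$ and $\vartheta=M_{j-1}/M_j$, and multiply the resulting functions by $M_j$ to obtain a family $\calg_j$. Let $\cals_j$ consist of those sets $[g>M_{j-1}]$, with $g\in\calg_j$, which have measure at most $2/M_{j-1}$.

We claim that $|\calg_j|\le N^{\eta_j^{-603}}$. Indeed, since $\eta_{j-1}=\eta_j^{1/2}$, induction gives $|\calt_j|\le1+N^{\eta_j^{-600}}+jN^{\eta_j^{-302}}$. Hence $2|\calt_j|+3\le N^{\eta_j^{-601}}$, and the claim follows. As $603(k+2)\le1005k$, part (a) is proved.

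For part (b), set $h_J=f$. Given $h_j\colon G\to[0,M_j]$, let $g_j\in\calg_j$ be its approximation from Lemma \ref{l3.2}, and put
\[ B_j=[g_j>M_{j-1}] \ \text{ and } \ h_{j-1}=g_j\one_{G\setminus B_j}. \]
Thus $|\langle h_j-g_j,\phi\rangle|\le\eta_jM_j$ for all $\phi\in\calt_j\cup\{\one_{B_j}\}$. By telescoping and Theorem \ref{t2.1},
\begin{equation} \label{e5.1}
\Lambda(h_{j-1})\le\Lambda(g_j)\le\Lambda(h_j)+2k\eta_jM_j^k=\Lambda(h_j)+2kM_j^{-2}.
\end{equation}
Testing against the constant function gives $\int g_j\,d\mu\le1+\sum_{i\ge j}\eta_iM_i\le2$, and so $B_j\in\cals_j$. In particular, $\one_{B_j}\in\calt_i$ for every $i>j$. Since $h_{i-1}\le g_i$, it follows that
\[ \int_{B_j}h_j\,d\mu\le\int_{B_j}f\,d\mu+\sum_{i>j}\eta_iM_i\le\omega_j(f)+\eta_jM_j. \]
Consequently,
\begin{equation} \label{e5.2}
\int h_{j-1}\,d\mu=\int g_j\,d\mu-\int_{B_j}g_j\,d\mu\ge\int h_j\,d\mu-\omega_j(f)-3\eta_jM_j.
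\end{equation}
Summing \eqref{e5.1} and \eqref{e5.2} over $j$, we see that $h=h_{-1}$ has the required properties.
\end{proof}

\noindent 5.2. \textbf{Proof of Theorem \ref{t2.2}.} Choose $\zeta\ge1$ with $C(2/\zeta)^{1-1/p}\le\delta/4$, and set $c=\frac12\Sz(k,\delta/2\zeta)$. Then choose $L\ge1/c$ so large that Proposition \ref{p5.1} applies and
\[ \frac1L+\sum_{j\ge0}C(2/M_j)^{1-1/p}\le\frac\delta4. \]
Let $\cals=\bigcup_j\cals_j$. A member of $\cals$ of measure at least $\beta$ belongs either to $\cals_0$ or to some $\cals_j$ with $m_j=M_{j-1}^{2010k}\le(2/\beta)^{2010k}$. This proves part (a).

For part (b), by scaling $f$ down we may assume that $\int f\,d\mu=\delta$. Apply Proposition \ref{p5.1} with any $J$ such that $f\le M_J$. Since $f$ is regular on $\cals$, the resulting function satisfies $\int h\,d\mu\ge\delta/2$. Therefore $\Lambda(f)\ge\Lambda(h/\zeta)-1/L\ge c$. \qed


\section{Szemer\'edi's theorem at the random threshold}

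To prove Theorem \ref{t2.3} we first replace the sparse set by a function whose height is a small power of $N$. We may assume that $\ee\le1/(2k)$, and we set
\[ n=\lceil N^{1-1/(k-1)+\ee/2}\rceil \ \text{ and } \ M=N^{1/(7000k)}. \]

\noindent 6.1. \textbf{Progression-free samples.} For a probability density $g$ on $G$, let $\Pi(g)$ be the probability that a set of $n$ independent samples from $g\,d\mu$ contains no progression.

\begin{lem} \label{l6.1}
Let $N$ be large, let $g$ be a probability density, and set $w(g)=\frac{16k}{n}\log\frac{2}{\Pi(g)}$. There exists $g'$ with $0\le g'\le\min\{g,M\}$ such that
\[ \int g'\,d\mu\ge1-\int_{[g>M]}g\,d\mu-2kw(g) \ \text{ and } \ \Lambda(g')\le w(g)+\frac{M^{k-1}}N. \]
\end{lem}

\begin{proof}
Let $g_1=g\one_{[g\le M]}$. We index progressions by pairs $(x,d)$ with $d\ne0$. Let $\mathcal E$ be a maximal family of progressions subject to the condition that, for every $y\in G$,
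\[ \deg(y):=\frac1N\sum_{P\in\mathcal E:\,y\in P}\ \prod_{z\in P\setminus\{y\}}g_1(z)\le1. \]
Put $w=N^{-2}\sum_{P\in\mathcal E}\prod_{z\in P}g_1(z)$, $Z=[\deg>1/2]$ and $g'=g_1\one_{G\setminus Z}$.

Since $\int g_1\deg\,d\mu=kw$, we have $\int_Zg_1\,d\mu\le2kw$. One progression contributes at most $M^{k-1}/N\le1/2$ to any degree, so by maximality every progression which avoids $Z$ belongs to $\mathcal E$. Adding the terms with $d=0$, we get $\Lambda(g')\le w+M^{k-1}/N$. It remains to show that $w\le w(g)$.

Take a Poisson number of samples from $g\,d\mu$, with mean $n/2$. They contain no progression with probability at least $\Pi(g)/2$. Each $x$ appears among them independently, with probability at least $1-\exp(-ng_1(x)/2N)\ge\alpha g_1(x)$, where $\alpha=n/4N$; here we used $nM\le N$. Hence the random set $R$ which contains each $x$ independently with probability $\alpha g_1(x)$ has no progression with probability at least $\Pi(g)/2$.

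We apply Janson's inequality to $R$ and $\mathcal E$. We have $\Delta_0=\alpha^kN^2w$. A progression meets at most $k^4$ progressions in two or more points, so the bound on the degrees gives
\[ \Delta\le\Delta_0(k\alpha^{k-1}N+k^4)\le2k\alpha^{k-1}N\Delta_0. \]
Thus $\Pi(g)/2\le\exp(-\alpha Nw/4k)=\exp(-nw/16k)$, as required.
\end{proof}

\noindent 6.2. \textbf{Proof of Theorem \ref{t2.3}.} Put $C'=C/\delta$ and $\zeta=32C'$. With the notation of Proposition \ref{p5.1}, choose $L\ge6$ so large that the proposition applies and
\begin{equation} \label{e6.1}
\sum_{j\ge0}4C'M_j^{-1/2}\le\frac18 \ \text{ and } \ \frac3L<\Sz\Big(k,\frac1{2\zeta}\Big).
\end{equation}
Then choose $0<\kappa\le1/(10^4k)$ with $(m_0+1)^\kappa\le2$.

Suppose that, with probability greater than $\gamma$, there is a progression-free set $A$ with $\int_A\nu\,d\mu\ge\delta$. Condition on this event, select such a set, and let $f=\nu\one_A/\int_A\nu\,d\mu$. This is a random probability density with $f\le\nu/\delta$. Let $\mathcal B$ be any family of at most $N^m$ sets of measure at most $\beta$, where $m$ is an integer with $m+1\le N^{1-1/(k-1)+\ee}$. By \eqref{e1.1} and a union bound,
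\begin{equation} \label{e6.2}
\ave\max_{B\in\mathcal B}\int_Bf\,d\mu\le C'(m+1)^\kappa\beta+\frac1{\delta\log N}+\frac1{\gamma N}.
\end{equation}

We now condition on a few elements of $A$ to make further elements nearly independent. This device is known as pinning or correlation rounding; see \cite{Mo,RT}. Given $f$, let $x_1,x_2,\dots$ be independent samples from $f\,d\mu$. Unconditionally this sequence is exchangeable, so the Shannon entropies $H_s=H(x_{s+1}\,|\,x_1,\dots,x_s)$ are nonincreasing. They lie in $[0,\log N]$, and hence there is $s\le n\log^2N$ with $H_s-H_{s+n}\le1/\log N$. Let
\[ g=\ave(f\,|\,x_1,\dots,x_s). \]
Given $x_1,\dots,x_s$, each later sample has law $g\,d\mu$. The expected relative entropy of the conditional law of $(x_{s+1},\dots,x_{s+n})$ with respect to $(g\,d\mu)^{\otimes n}$ is therefore
\[ nH_s-\sum_{i=0}^{n-1}H_{s+i}\le\frac n{\log N}. \]
This conditional law is supported on progression-free tuples, so its relative entropy is at least $\log(1/\Pi(g))$. It follows that
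\begin{equation} \label{e6.3}
\ave\,w(g)=o(1).
\end{equation}

The set $[g>M]$ has measure at most $1/M$ and is determined by $x_1,\dots,x_s$. By \eqref{e6.2} with $m=s$,
\begin{equation} \label{e6.4}
\ave\int_{[g>M]}g\,d\mu=\ave\int_{[g>M]}f\,d\mu\le\frac{C'N^\kappa}M+o(1)=o(1).
\end{equation}

Let $J$ be minimal with $M_J\ge M$. Then $J=O(\log\log N)$ and $m_J\le M^{2010k}\le N^{1/3}$, so \eqref{e6.2} applies to $\cals_0,\dots,\cals_J$. For $j\ge1$ we have $(m_j+1)^\kappa\le2M_{j-1}^{1/2}$. Since $\omega_j$ is convex, Jensen's inequality gives
\begin{equation} \label{e6.5}
\ave\sum_{j=0}^J\omega_j(g)\le\ave\sum_{j=0}^J\omega_j(f)\le\frac{4C'}\zeta+\sum_{j\ge0}4C'M_j^{-1/2}+o(1)\le\frac14+o(1).
\end{equation}

By \eqref{e6.3}--\eqref{e6.5}, for large $N$ some outcome satisfies
\[ 2kL\,w(g)+\int_{[g>M]}g\,d\mu+\sum_{j=0}^J\omega_j(g)\le\frac13. \]
Let $g'$ be given by Lemma \ref{l6.1}, and apply Proposition \ref{p5.1} to $g'$. We obtain $h\colon G\to[0,\zeta]$ with $\int h\,d\mu\ge1/2$ and $\Lambda(h)\le3/L$. This contradicts \eqref{e6.1} and Szemer\'edi's theorem for $h/\zeta$. \qed


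\section{Narrow progressions in sifted sets}

In this section we prove Theorem \ref{t2.4}. The letter $q$ denotes a prime, and $C_0,C_1,C_2$ are absolute constants. We may assume that $\ee\le\kappa\le1/(20k)$.
\medskip

\noindent 7.1. \textbf{Preliminaries.} Let $V(z)=\prod_{q\in\calq,\,q\le z}(1-1/q)$. By partial summation, $V(z)=(\log z)^{-\kappa+o(1)}$, and for all sufficiently large $y\le z$,
\begin{equation} \label{e7.1}
V(y)/V(z)\le2(\log z/\log y)^{2\kappa}.
\end{equation}
Wirsing's theorem \cite{Wi} gives $|S_\calq(X)|\sim e^{\gamma_0\kappa}XV(X)/\Gamma(1-\kappa)$, where $\gamma_0$ is Euler's constant. In particular, $|S_\calq(X)|\ge XV(X)/2$ for large $X$.

Choose a prime $N$ between $(\log X)^{\kappa(k-1)+\ee/2}$ and twice this number, so that $N\le(\log X)^{1/10}$. There is $\ee'>0$, independent of $X$, such that for large $X$,
\begin{equation} \label{e7.2}
V(X)\ge N^{-1/(k-1)+3\ee'}.
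\end{equation}
Set $m_*=N^{1-1/(k-1)+\ee'}$ and $w=\sqrt{\log N}$. Let $W$ and $P$ be the products of the primes of $\calq$ up to $w$ and up to $N$, respectively. Then $W=N^{o(1)}$ and $P=X^{o(1)}$.

Let $X'$ be the least multiple of $P$ with $X'\ge X$, and let $x$ be uniform among the integers in $[X']$ which are coprime to $W$. We regard $\Omega=\{1,\dots,\lfloor N/2\rfloor\}$ as a subset of $G$, and we define
\[ S_x=\{h\in\Omega:x+Wh\text{ has no prime factor in }\calq\} \ \text{ and } \ \nu=\frac{V(w)}{V(X)}\one_{S_x}. \]

\begin{prop} \label{p7.1}
For large $X$, the random function $\nu$ is $(C_0,6\kappa)$-regular up to level $m_*$.
\end{prop}

\noindent 7.2. \textbf{Proof of Proposition \ref{p7.1}.} Fix $m\le m_*$ and $B$, which we may take to be a subset of $\Omega$. We treat small and large primes separately, as in the random sieve of \cite{BFT}.

\begin{claim} \label{c7.2}
There is a set $B'$, determined by $x$ modulo $P$, with $S_x\cap B\subseteq B'\subseteq B$, such that with probability at least $1-N^{-m}/2$,
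\begin{equation} \label{e7.3}
\frac{V(w)}{V(N^2)}\,|B'|\le C_1m^{2\kappa}|B|+\frac{N}{\log^4N}\one_{m<\log N}.
\end{equation}
\end{claim}

\begin{proof}
If $m\ge\log N$, take $B'=B$ and use \eqref{e7.1}. Otherwise let $y=\log^{20}N$, and let $B'$ consist of all $h\in B$ such that $x+Wh$ has no prime factor in $\calq\cap(y,N]$. The residues of $x$ modulo these primes are independent and uniform, and changing the residue modulo $q$ changes $|B'|$ by at most $2N/q$. By the bounded differences inequality,
\[ |B'|\le\frac{V(N)}{V(y)}|B|+\frac N{\log^5N} \]
except with probability $\exp(-\log^{10}N/16)\le N^{-m}/2$. By \eqref{e7.1}, the ratios $V(w)/V(y)$ and $V(N)/V(N^2)$ are bounded by absolute constants, and $V(w)/V(N^2)\le\log N$. This gives \eqref{e7.3}.
\end{proof}

From now on we condition on $x$ modulo $P$, so that $B'$ is fixed. We may assume that $B'$ is nonempty. Set
\[ b=\lceil20m\log(2m)\rceil,\quad R=X^{1/(10b)},\quad \calq'=\calq\cap(N^2,R],\quad U=V(R)/V(N^2), \]
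and note that $b\le N$ and $R>N^2$.

We use the smooth Selberg weights of \cite[Appendix D]{GT2}. Fix a smooth $\chi\colon\rr\to[0,1]$, supported in $[-1,1]$, with $\chi(0)=1$. For $h\in B'$ let $\calq_h$ be the set of primes of $\calq'$ which divide $x+Wh$, and put
\begin{equation} \label{e7.4}
\varrho_h=\Big(\sum_{F\subseteq\calq_h}(-1)^{|F|}\chi\Big(\sum_{q\in F}\frac{\log q}{\log R}\Big)\Big)^2.
\end{equation}
Then $\varrho_h\ge0$, and $\varrho_h=1$ if $h\in S_x$.

Let $\ave'$ denote expectation in the model where all the events $q\in\calq_h$ are independent, with probabilities $\pi_q=1/(q-|B'|+1)$. Note that $1/q\le\pi_q\le2/q$.

\begin{claim} \label{c7.3}
We have $\bar\varrho:=\ave'\varrho_h\le C_2U$ and $\ave'\varrho_h^2\le C_2U$.
\end{claim}

\begin{proof}
Write $e^u\chi(u)=\int\psi(t)e^{-itu}\,dt$, where $\psi$ decreases rapidly. The sum in \eqref{e7.4} equals $\int\psi(t)\prod_{q\in\calq_h}(1-q^{-(1+it)/\log R})\,dt$. The factor indexed by $q$ has modulus at most $a_q(t)=\min\{2,(1+|t|)\log q/\log R\}$. For $j\in\{1,2\}$, H\"older's inequality gives
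\[ \ave'\varrho_h^j\le\|\psi\|_{L_1}^{2j-1}\int|\psi(t)|\prod_{q\in\calq'}\big(1-\pi_q+\pi_qa_q(t)^{2j}\big)\,dt. \]
The product is at most $U\exp\big(\sum_{q\le R}2a_q(t)^{2j}/q\big)$. By Mertens' estimates this is $O\big(U(2+|t|)^{32}\big)$, with an absolute implied constant.
\end{proof}

\begin{claim} \label{c7.4}
For a partition $B'=B_1\cup\dots\cup B_b$ let $\Phi=\prod_{i=1}^b\big(\sum_{h\in B_i}(\varrho_h-\bar\varrho)\big)^2$. Then $\ave_x\Phi\le2(C_2U|B'|/b)^b+1$.
\end{claim}

\begin{proof}
As a function of $x$, the quantity $\Phi$ is a linear combination of indicators of residue classes to moduli coprime to $P$. The sum of the absolute values of the coefficients is at most $(N(R^2+C_2))^{2b}=X^{2/5+o(1)}$. The probability of each class differs from its density by at most $P/X$. Hence, at a cost of at most $1$, we may suppose that the residues of $x$ modulo the primes of $\calq'$ are independent and uniform.

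In that case each $q\in\calq'$ belongs to at most one $\calq_h$, and to a given one with probability $1/q$. This is exactly the independent model conditioned on the event that no prime belongs to two of the sets $\calq_h$. That event fails with probability at most $\frac{N^2}8\sum_{q>N^2}4q^{-2}\le\frac12$. Since $\Phi\ge0$, we get $\ave_x\Phi\le2\ave'\Phi+1$. Finally, by independence and Claim \ref{c7.3}, we have $\ave'\Phi\le\prod_iC_2U|B_i|\le(C_2U|B'|/b)^b$.
\end{proof}

Put $K=4C_2U|B'|+m_*N^{\ee'}$, so that $K/b\ge N^{\ee'/2}$. Assign the elements of $B'$ to the blocks $B_1,\dots,B_b$ independently and uniformly. Suppose that $|S_x\cap B|\ge K$. By Chernoff's inequality, with probability at least $1/2$ every block satisfies $|S_x\cap B_i|\ge K/2b$ and $\bar\varrho|B_i|\le K/3b$. In that case $\Phi\ge(K/6b)^{2b}$. So Claim \ref{c7.4} gives
\[ \prob(|S_x\cap B|\ge K)\le6(36b/K)^b. \]
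If $m\le N^{1/4}$, then $36b/K\le N^{-1/5}$ and $b\ge10m$. If $m>N^{1/4}$, then $36b/K\le1/e$ and $b\ge5m\log N$. In both cases the probability is at most $N^{-m}/2$.

By \eqref{e7.1}, we have $V(R)/V(X)\le2(10b)^{2\kappa}\le4m^{4\kappa}$. Using also \eqref{e7.2} and \eqref{e7.3}, we conclude that with probability at least $1-N^{-m}$,
\[ \int_B\nu\,d\mu\le\frac{V(w)}{V(X)}\cdot\frac KN\le4C_2\frac{V(R)}{V(X)}\cdot\frac{V(w)}{V(N^2)}\cdot\frac{|B'|}N+N^{-\ee'}\le C_0m^{6\kappa}\mu(B)+\frac1{\log N}. \]
This proves Proposition \ref{p7.1}. \qed
\medskip

\noindent 7.3. \textbf{Proof of Theorem \ref{t2.4}.} Let $\kappa_0=\kappa(k,C_0,\delta/10)/6$, with the constant chosen in Subsection 6.2.

For part (a), let $A_x=\{h\in\Omega:x+Wh\in A\}$ and $Y=\int_{A_x}\nu\,d\mu$. There are $X'V(w)$ possible values of $x$, and every element of $A$ which exceeds $WN$ has exactly $|\Omega|$ representations as $x+Wh$. Hence
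\[ \ave\,Y\ge\frac{|\Omega|}N\cdot\frac{|A|-WN}{X'V(X)}\ge\frac\delta5. \]
Proposition \ref{p7.1} with $m=1$ shows that $Y\le C_0+1$ except with probability $1/N$. Moreover, $Y\le1/V(X)\le N^{1/2}$ always. Therefore $\prob(Y\ge\delta/10)$ is bounded below by a positive constant independent of $X$.

By Theorem \ref{t2.3}, some $A_x$ contains a progression in $G$. Since $A_x\subseteq\Omega$, this is also a progression of integers. It yields a progression in $A$ with common difference at most $WN\le(\log X)^{\kappa(k-1)+\ee}$.

For part (b), fix $1\le d\le(\log X)^{\kappa(k-1)-\ee}$. The first term of a progression in $S_\calq(X)$ with difference $d$ avoids $k$ residue classes modulo every $q\in\calq\cap(\log X,X]$. By the upper bound sieve \cite[Theorem 2.2]{HR}, the number of integers up to $X$ with this property is
\[ O_k\Big(X\prod_{q\in\calq\cap(\log X,X]}(1-k/q)\Big)=X(\log X)^{-\kappa k+o(1)}. \]
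Summing over $d$ gives $o(|S_\calq(X)|)$ progressions. Deleting one element from each of them leaves the required set. \qed


\end{document}
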